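\documentclass[a4paper]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\Po}{\mathsf P}
\newcommand{\En}{\mathsf E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}[thm]{Remark}
\numberwithin{equation}{section}

\title[Global existence down to the scaling exponent]{Global existence down to the scaling exponent for defocusing dispersive equations with higher-order nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study defocusing equations of Schr\"odinger or Korteweg-de Vries type over $\R^d$ whose kinetic energy is given by a general homogeneous elliptic symbol. We prove that, for odd nonlinearities of sufficiently high order, the sharp local theory is global for all data in the mass-supercritical, energy-subcritical range. Order $5$ suffices when the scaling exponent satisfies $s_c\ge1/2$, and order $17$ always suffices. The result holds in a space containing every $H^s$ with $s>s_c$. It requires no convexity, nondegenerate curvature or Morawetz inequality. The main step shows that truncated energies of size $\epsilon^2$ are almost conserved for a time $\exp(c\log^2(1/\epsilon))$. Applications are given to Korteweg-de Vries, Zakharov-Kuznetsov and Schr\"odinger equations with dispersion of general order.
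\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting and motivation of the problem}
Let $k\ge5$ be odd and $f(u)=|u|^{k-1}u$. We study the equation
\begin{equation}\label{eq}
\partial_tu=J\big(a(D)u+f(u)\big),\qquad u(0)=u_0,\qquad x\in\R^d,
\end{equation}
where $a$ is even, homogeneous of degree $2h$, and smooth and positive away from the origin. We allow two structures:
\begin{itemize}
\item[(K)] $J=\partial_{x_1}$, $u$ is real-valued, and $h>1/2$;
\item[(S)] $J=-i$, $u$ is complex-valued, and either $h>1$ or $a$ is a quadratic form.
\end{itemize}
Let $n\in\{0,1\}$ be the order of $J$ and write $Ja(D)=-iL(D)$. Then $L$ is real and homogeneous of degree $\ell=2h+n\ge2$. Smooth solutions conserve the $L^2$ norm and the energy
$$E(u)=\frac12\|a(D)^{1/2}u\|_2^2+\frac1{k+1}\|u\|_{k+1}^{k+1}.$$
The equation is invariant under $u\mapsto u^{(N)}(t,x)=N^{-\frac{2h}{k-1}}u(N^{-\ell}t,N^{-1}x)$, which singles out the exponent
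$$s_c=\frac d2-\frac{2h}{k-1}.$$
Throughout, we assume $0<s_c<h$.

Correia and Leite \cite{CL} showed that a certain multiplier estimate, once known for one order and one dimension, yields local well-posedness for all $s>s_c$ at higher orders and, for separable dispersions, in higher dimensions. Their aim is a unified local theory of semilinear dispersive equations. The corresponding global question is whether the following holds:
\begin{equation}\label{principle}
\textit{if the energy is coercive, every solution in $H^s$, $s>s_c$, is global.}
\end{equation}
The difficulty is that no conservation law controls $H^s$ for $s_c<s<h$.

The classical tools are the high-low decomposition of Bourgain \cite{B} and the $I$-method \cite{CKSTT}. They bound the change of a truncated energy on each local existence interval and add up these changes. Since the number of intervals is large, they usually stop well above $s_c$. For the generalized Korteweg-de Vries equation, for example, they give $s>\frac{4(k-2)}{5(k-1)}$ \cite{FLP}. The full range $s>s_c$, together with scattering, was reached very recently for the cubic Schr\"odinger equation in $\R^3$ by Su and Zhao \cite{SZ}, and for Schr\"odinger equations in $\R^2$ in \cite{planar}. See also \cite{MMSZ,W}. These works concern the dispersion of the Laplacian.

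Our goal is to prove \eqref{principle} for the whole class \eqref{eq}, as soon as the order $k$ is high enough. The symbol $a$ is subject to no further condition. We work in the space $\mathcal H$ defined by
$$\|u\|_{\mathcal H}=\big\|\jap\xi^{s_c}\,\omega(\jap\xi)\,\hat u\big\|_{L^2},\qquad \omega(N)=\exp\big(C_*\sqrt{\log N}\big),$$
where $C_*$ is any sufficiently large constant, depending on the equation. This space is strictly larger than $\bigcup_{s>s_c}H^s$.

\subsection{Applications}
We begin with three families of examples. The first one has Korteweg-de Vries or Benjamin-Ono type dispersion.

\begin{thm}\label{thm:kdv}
Let $\alpha>1$, and let $k\ge17$ be odd with $k>2\alpha+1$. The equation $\partial_tu=\partial_x(|D|^\alpha u+u^k)$ is globally well-posed in $\mathcal H$, and in $H^s(\R)$ for every $s>\frac12-\frac\alpha{k-1}$.
\end{thm}

The second one consists of Zakharov-Kuznetsov equations of fractional or higher order.

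\begin{thm}\label{thm:zk}
Let $d\ge2$, $h>1/2$, and let $k\ge5$ be odd with $1/2\le s_c<h$. The equation $\partial_tu=\partial_{x_1}((-\Delta)^hu+u^k)$ is globally well-posed in $\mathcal H$, and in $H^s(\R^d)$ for every $s>s_c$.
\end{thm}

The third one consists of Schr\"odinger equations with a general elliptic operator.

\begin{thm}\label{thm:nls}
Let $a$ be a positive homogeneous polynomial of degree $2h\ge d$, and let $k\ge5$ be odd with $k>1+4h/d$. Suppose that $(d-1)(k-1)\ge4h$ or that $k\ge17$. The equation $i\partial_tu=a(D)u+|u|^{k-1}u$ is globally well-posed in $\mathcal H$, and in $H^s(\R^d)$ for every $s>s_c$.
\end{thm}

\subsection{Statement of the abstract results}
Our only additional assumption is
\begin{equation}\label{hyp}
s_c\ge1/2\qquad\text{or}\qquad k\ge17.
\end{equation}
In agreement with \cite{CL}, it is preserved when $k$ or $d$ increases.

\begin{thm}[From local to global]\label{thm:main}
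Assume $0<s_c<h$ and \eqref{hyp}. Then \eqref{eq} is globally well-posed in $\mathcal H$, and in $H^s(\R^d)$ for every $s>s_c$. If $s_c<s<h$, then
$$\|u(t)\|_{H^s}\le C(\|u_0\|_{H^s})\exp\big(C_s\sqrt{\log(3+|t|)}\big),\qquad t\in\R.$$
\end{thm}

Uniqueness holds in the Bourgain spaces of Proposition \ref{prop:lwp}, and the flow is locally Lipschitz on compact time intervals. The theorem follows from an estimate for the scale-invariant truncated energies
$$\En_N(t)=N^{-2(h-s_c)}E(P_{\le N}u(t)),\qquad N\in2^{\mathbb Z}.$$

\begin{thm}[Long-time almost conservation]\label{thm:ac}
Assume $0<s_c<h$ and \eqref{hyp}. The following holds for every sufficiently large $C_0$. Let $u\in C([0,T],H^\infty)$ solve \eqref{eq}, and suppose that for all dyadic $N\ge N_0$
$$\sup_{[0,T]}\En_N\le\epsilon_N^2,\qquad \epsilon_{2N}\le\epsilon_N\le2^h\epsilon_{2N},\qquad 0<\epsilon_N\le\exp\big(-C_0\sqrt{\log(3+TN^\ell)}\big).$$
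Then $|\En_N(t)-\En_N(0)|\lesssim\epsilon_N^3$ for all $N\ge N_0$ and $t\in[0,T]$.
\end{thm}

Let us describe the mechanism. The low frequencies need not disperse. However, their energy density moves slowly, so a high-frequency wave crosses it only once. This bounds the total interaction independently of the length of the time interval, apart from small losses. The error is the total interaction at a lower frequency, multiplied by a small factor. After about $\log(1/\epsilon)$ such steps, a trivial bound closes the argument.

When $s_c<1/2$, the energy does not control the phase shift that the low frequencies produce on a fast wave, and the free Strichartz estimates cannot be used. We replace them by an $L^8$ estimate which is insensitive to such shifts.

\begin{nb}
Several ingredients come from earlier work. Lemma \ref{lem:dc} is a form of the div-curl lemma \cite{T}. Its use for bilinear estimates follows Planchon and Vega \cite{PV} and Ifrim and Tataru \cite{IT}. Induction on frequency over long time intervals goes back to Dodson \cite{D}. For the Laplacian, high-low interaction estimates and almost conservation over polynomially long times appear in \cite{SZ,planar}, which are the closest predecessors of Theorem \ref{thm:ac}. We also use a normal form \cite{S} and the broad-narrow decomposition of Bourgain and Guth \cite{BG}.
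\end{nb}

\begin{nb}
We do not reach $H^{s_c}$ itself, and we make no claim about scattering. The cubic case, and the orders $k<17$ when $s_c<1/2$, are not covered.
\end{nb}

Theorems \ref{thm:main} and \ref{thm:ac} are proved in Section \ref{sec:proof}. The three applications are derived in Sections \ref{sec:kdv}, \ref{sec:zk} and \ref{sec:nls}.

\section{Proof of the abstract results}\label{sec:proof}
\subsection{Preliminaries}
We write $\jap{\cdot,\cdot}$ for the real part of the $L^2$ product and $\|g\|_{L^2(w)}^2=\int w|g|^2$. The symbol of $P_{\le N}$ is smooth and radial, equals $1$ for $|\xi|\le N$, and vanishes for $|\xi|\ge2N$. We set $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. The spectrum of a function is its spatial Fourier support.

The letter $\kappa$ denotes a positive rapidly decreasing function, which may change from line to line. On $\R$, $\Po_R$ is the Poisson kernel of width $R$ and $\M$ is the Hardy-Littlewood maximal operator. Given a unit vector $e$, a function of $y\in\R$ is regarded as a function on $\R^d$ through $y=x\cdot e$.

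Observe that $\nabla L(\xi)\ne0$ for $\xi\neq0$. This follows from Euler's identity where $L\ne0$, and from $|\partial_1L|=a$ where $L=0$. Moreover, $D^2L(\xi)\xi=(\ell-1)\nabla L(\xi)\ne0$. By compactness, there is $c_0>0$ with the following property. For every small $\theta_0$, we can write $P_1=\sum_\nu\chi_\nu(D)$, with finitely many $\chi_\nu\in C_c^\infty(B(\xi_\nu,\theta_0))$, and find unit vectors $e_\nu$ such that
\begin{equation}\label{sector}
|\partial_{e_\nu}L|\ge c_0,\qquad|\partial_{e_\nu}^2L|\ge c_0\qquad\text{on }B(\xi_\nu,4\theta_0).
\end{equation}
By van der Corput's lemma, the kernel of $P_1e^{-itL(D)}$ is $O(\jap t^{-1/2})$. The usual $TT^*$ argument and Bernstein's inequality give
\begin{equation}\label{str}
\|\chi_\nu(D)e^{-itL(D)}\phi\|_{L^r_{t,x}}\lesssim\|\phi\|_2,\qquad r\ge6.
\end{equation}

We say that a density $\rho(t,y)\ge0$ has \emph{velocity} $c$, \emph{tolerance} $\tau$ and \emph{defect} $\Delta$ if, for all bounded Lipschitz functions $\varphi(y)$,
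$$\Big|\int\varphi\,\partial_t\rho\,dy-c\int\varphi'\rho\,dy\Big|\le\tau\int|\varphi'|\rho\,dy+\|\varphi\|_\infty r(t),\qquad\int r(t)\,dt\le\Delta.$$
Its \emph{mass} is $m=\sup_t\int\rho\,dy$. Convolution with a probability density preserves these four parameters.

\begin{lem}\label{lem:dc}
If two densities satisfy $|c_1-c_2|\ge2(\tau_1+\tau_2)$, then
$$|c_1-c_2|\iint\rho_1\rho_2\,dy\,dt\le2(m_1m_2+m_1\Delta_2+m_2\Delta_1).$$
\end{lem}
\begin{proof}
The function $I(t)=\iint_{y<y'}\rho_1(t,y)\rho_2(t,y')$ takes values in $[0,m_1m_2]$. Testing with $\int_y^\infty\rho_2$ and $\int_{-\infty}^y\rho_1$, we get
$$\Big|I'-(c_2-c_1)\int\rho_1\rho_2\Big|\le(\tau_1+\tau_2)\int\rho_1\rho_2+m_2r_1+m_1r_2.$$
It remains to integrate in time.
\end{proof}

Let $S_\theta$ be the class of symbols, possibly $\ell^2$-valued, with $|\partial^\alpha\sigma|\le C_\alpha\theta^{-|\alpha|}$.

\begin{lem}\label{lem:comm}
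Let $\sigma\in S_\theta$ and $0<w(x)\lesssim\jap{\theta(x-x')}^2w(x')$. Then $\sigma(D)$ is bounded on $L^2(w^{\pm1})$. It is also bounded on $\ell^r_iL^2(\{i\le\theta x\cdot e<i+1\})$, $1\le r\le\infty$. If
\begin{equation}\label{lip}
|U(x)-U(x')|\lesssim\theta^{-1}\jap{\theta(x-x')}^3w(x),
\end{equation}
then $\|[\sigma(D),U]g\|_{L^2(1/w)}\lesssim\theta^{-1}\|g\|_{L^2(w)}$.
\end{lem}
\begin{proof}
Rescale to $\theta=1$. The product of the kernel of $\sigma(D)$ with any monomial has bounded Fourier transform. Hence, for unit cubes $B,B'$, the operator $1_B\sigma(D)1_{B'}$ has $L^2$ norm $O(\jap{\operatorname{dist}(B,B')}^{-A})$ for every $A$. For the commutator, subtract from $U$ its value at the center of $B$. Schur's test gives all the claims.
\end{proof}

Here is a consequence. Suppose that, on the spectrum of $z$,
$$L(\xi)=c\,\xi\cdot e+L_\perp(\xi-(\xi\cdot e)e)+\theta^2\sigma(\xi),$$
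with $L_\perp$ and $\sigma\in S_\theta$ real. The function $\psi=\Po_{1/\theta}*\varphi$ commutes with $L_\perp$ and satisfies \eqref{lip} with $w=\Po_{1/\theta}*|\varphi'|$. Therefore
\begin{equation}\label{flux}
2\jap{\psi z,-iL(D)z}=c\int\psi'|z|^2+O\Big(\theta\int(\Po_{1/\theta}*|\varphi'|)|z|^2\Big).
\end{equation}
For spectrum in $B(\xi_\nu,\theta_0)$, this holds with $\theta=\theta_0$, $e=e_\nu$ and $c=c_\nu:=\partial_{e_\nu}L(\xi_\nu)$. We fix $\theta_0$ so small that the resulting tolerance is at most $c_0/16$.

\subsection{Local theory}
The next result follows the argument of Kenig, Ponce and Vega \cite{KPV}. In this subsection, the lowest dyadic piece is $P_{\le1}$. Let $\mathfrak m(N)=N^{s_c}\omega(N)$, or $\mathfrak m(N)=N^s$ with $s>s_c$. Let $Q_j$ localize to $\jap{\tau+L(\xi)}\sim2^j$, and put
$$\|u\|_{X_\pm}=\sum_{j\ge0}2^{\pm j/2}\|Q_ju\|_{L^2},\qquad\|u\|_{X_\pm^{\mathfrak m}}^2=\sum_N\mathfrak m(N)^2\|P_Nu\|_{X_\pm}^2.$$

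\begin{prop}\label{prop:lwp}
Equation \eqref{eq} is locally well-posed in $\mathcal H$ and in $H^s$, $s>s_c$, with solutions in the restriction of $X_+^{\mathfrak m}$. The existence time depends only on the norm of the data, and additional Sobolev regularity persists on the same interval.
\end{prop}
\begin{proof}
By nonstationary phase for $|x|\gg|t|$, the kernel of $P_1e^{-itL(D)}$ is $O(\jap x^{-1/2})$, uniformly in $t$. The $TT^*$ argument gives an $L^4_yL^\infty_{t,e^\perp}$ bound in every direction $e$. Interpolating with $L^\infty$ and rescaling,
$$\|P_Ne^{-itL(D)}\phi\|_{L^{k-1}_yL^\infty_{t,e^\perp}}\lesssim N^\gamma\|\phi\|_2,\qquad\gamma=\frac d2-\frac1{k-1}=s_c+\frac{2h-1}{k-1}.$$
Since $\gamma>0$, this includes the lowest piece. On a small sector where $|\partial_eL|\sim N^{\ell-1}$, Plancherel's theorem gives an $L^\infty_yL^2_{t,e^\perp}$ bound with constant $N^{(1-\ell)/2}$. Both bounds transfer to $X_+$.

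Consider $\iint u_0\cdots u_k$, possibly with conjugates, where $u_j$ has frequency $N_j$, and let $N=\max N_j\gg1$. The two largest frequencies are comparable. Split these two factors into small sectors, and for each pair of sectors choose a direction $e$ which is good for both. Apply the $L^\infty_yL^2$ bound to these factors and the maximal bound to the others. We obtain the constant $N^{1-\ell}\prod'N_j^\gamma$, where the product omits the two largest frequencies. Since $N_j^\gamma/\mathfrak m(N_j)\lesssim N^{\gamma-s_c}/\omega(N)$,
$$\frac{N_0^n\,\mathfrak m(N_0)}{\mathfrak m(N_1)\cdots\mathfrak m(N_k)}\,N^{1-\ell}\sideset{}{'}\prod N_j^\gamma\lesssim\omega(N)^{1-k},$$
whether or not $N_0$ is one of the two largest frequencies.

Let $\vartheta$ be a smooth time cutoff and $T\le1$. Bernstein's inequality bounds the $L^2$ norm of $\vartheta(t/T)J(u_1\cdots u_k)$ by $T^{1/2}N^C\prod\|u_j\|_{X_+}$. We use this bound for $N\lesssim1$ and for large modulations, so the sum over modulations costs at most $\log 2N$. Thus
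$$\|\vartheta(t/T)J(u_1\cdots u_k)\|_{X_-^{\mathfrak m}}\lesssim\sum_N(\log2N)^{k+1}\min\{\omega(N)^{1-k},T^{1/2}N^C\}\prod_{j=1}^k\|u_j\|_{X_+^{\mathfrak m}}.$$
The sum tends to $0$ with $T$. The time-localized Duhamel operator maps $X_-$ to $X_+$, so the contraction principle applies. Additional derivatives can be placed on the input of largest frequency, which gives persistence.
\end{proof}

\subsection{The interaction functional}
We now start the proof of Theorem \ref{thm:ac}. By scaling, $N_0=1$. Put $\epsilon=\epsilon_1$, and $\epsilon_N=\epsilon N^{-h}$ for $N<1$. Since $P_{\le N}=P_{\le N}P_{\le1}$ for $N<1$, we have $\En_N\lesssim\epsilon_N^2$ for all $N$. We only use frequencies $N\ge\epsilon^{1/(2h)}$, for which
\begin{equation}\label{small}
\epsilon_N\le\epsilon^{1/2},\qquad\epsilon_N\le\Gamma_N^{-C_0/2},\qquad\text{where }\Gamma_N=\exp\sqrt{\log(3+TN^\ell)}.
\end{equation}

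Write $a(D)=b^*b$. We take $b=a(D)^{1/2}$, except when $a$ is a quadratic form, in which case $b$ is a vector of first-order derivatives. Fix $0<\delta<\min\{1,2s_c\}$ with $d-1-\delta\notin\{2h,2h-2\}$. If $a$ is not a quadratic form, we also require $1+\delta<h+n$.

Let $K$ be an even probability density on $\R$ with $K(y)\sim\jap y^{-1-\delta}$ and spectrum in $[-1/64,1/64]$. It is obtained by convolving $\jap y^{-1-\delta}$ with the square of a band-limited Schwartz function. Given a solution $u$, define
\begin{gather*}
v=P_{\le1}u,\qquad v_*(x)=\sup_{x'}\jap{x'}^{-d-2}|v(x-x')|,\qquad\mathfrak e=\tfrac12|bv|^2+\tfrac1{k+1}|v|^{k+1},\\
\rho^e(t,y)=\int K(y-x\cdot e)\,\mathfrak e(t,x)\,dx,\qquad\rho(t,x)=\min_\nu\rho^{e_\nu}(t,x\cdot e_\nu).
\end{gather*}
The weights $\rho^e$, $\M\rho^e$ and $\rho$ are \emph{moderate}, meaning that $w(x)\lesssim\jap{x-x'}^{1+\delta}w(x')$. The function $v_*$ obeys the same inequality with a larger exponent. Hence convolution with $\kappa$ is bounded on $L^2$ weighted by any power of these functions. We use this without further mention.

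Set $(p,q)=(k-1,k+1)$ if $s_c\ge1/2$, and $(p,q)=(k+1,8)$ otherwise. For $0\le A\lesssim1$ and $B\ge0$, Young's inequality gives
\begin{equation}\label{young}
(A^{k-2}B^2)^{q'}\lesssim A^pB^2+B^q.
\end{equation}
In the second case, this requires $\frac87(k-2)\ge\frac{20}{21}(k+1)$, which is the condition $k\ge17$.

Let $\Lambda\gg k/\theta_0$ be a dyadic constant, to be fixed in Lemma \ref{lem:cross}. We define
$$\X(u)=\iint\rho|P_{>\Lambda/64}u|^2+v_*^p|P_{>1}u|^2+|P_{>1}u|^q+|P_{>1}u|^{k+1}\,dx\,dt,\qquad\X_N=\X(u^{(N)}).$$

Until the end of Section \ref{sec:self}, we fix $N$, replace $u$ by $u^{(N)}$ and $T$ by $TN^\ell$, and write
$$\eta=\epsilon_N,\qquad\Gamma=\Gamma_N,\qquad\X'=\X_{N/\Lambda},\qquad\X''=\X_{N/\Lambda^2}.$$
By \eqref{small}, $\Gamma^C\eta$ is small for any fixed $C$, once $C_0$ is large. Put
$$V=P_{\le1/\Lambda}u,\qquad H=u-V,\qquad H_0=P_{>1/64}u,\qquad u_1=P_{\le4}P_{>1/8}u.$$
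Let $\varrho^e$ and $\varrho$ be the densities of $u^{(1/\Lambda)}$, expressed in the present variables. Then $\X'\sim\int\mathsf x(t)\,dt$, where
$$\mathsf x(t)=\int\varrho|H_0|^2+V_*^p|H|^2+|H|^q+|H|^{k+1}\,dx.$$
Since $s_c>0$, we have $\|H\|_2\lesssim\eta$. Implicit constants may depend on $\Lambda$ unless otherwise stated.

\subsection{The low frequencies}
\begin{lem}\label{lem:point}
For every $e$,
$$v_*^{k+1}+|bv|^2+|v|^{k-2}|\nabla v|\lesssim\rho^e\lesssim\eta^2,\qquad|v|^{k-2}\lesssim(\rho^e)^{1/2},\qquad v_*^p\lesssim\M\rho^e.$$
The same bounds hold for $V$ and $\varrho^e$.
\end{lem}
\begin{proof}
Fix $x$ and let $r=\rho^e(x\cdot e)\lesssim\eta^2$. For $\mu\le2$, we have $\jap{\mu y}^{-2}\lesssim\mu^{-1-\delta}K(y)$. H\"older's inequality and the ellipticity of $a$ give, for $j=0,1$,
$$|\nabla^jP_{\le\mu}v(x)|\lesssim\mu^j(\mu^{d-1-\delta}r)^{\frac1{k+1}},\qquad|\nabla^jP_\mu v(x)|\lesssim\mu^{j-h}(\mu^{d-1-\delta}r)^{\frac12}.$$
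Taking $\mu=2$, and arguing in the same way for $bv$, we get $|v|^{k+1}+|bv|^2\lesssim r$. As $k\ge5$, this gives $|v|^{k-2}\lesssim r^{1/2}$.

Let $\beta=2h+1-2s_c+\delta$ and $\mu_0\sim r^{1/\beta}$. At $\mu=\mu_0$, both bounds above are comparable to $\mu_0^{j+2h/(k-1)}$. Use the first one at $\mu_0$ and sum the second one over $\mu_0<\mu\le2$. This yields
$$|\nabla^jv(x)|\lesssim\mu_0^{j+\frac{2h}{k-1}}+r^{1/2}.$$
Hence $|v|^{k-2}|\nabla v|\lesssim\mu_0^{2h+1}+r\lesssim r$, because $\beta\le2h+1$.

If $s_c\ge1/2$, repeat the argument with $r=\M\rho^e(x\cdot e)$ and $\delta=0$. The sum costs at most a factor $\log(1/r)$ on the term $r^{1/2}$. Now $\beta\le2h$, so $|v|^{k-1}\lesssim\mu_0^{2h}+r\lesssim r$. The bounds for $v_*$ follow because the weights are moderate.
\end{proof}

Let $R(H)=f(V+H)-f(V)-f'(V)H$, where $f'$ is the real differential. Then $|R(H)|\lesssim|V|^{k-2}|H|^2+|H|^k$. By \eqref{young}, we can write
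\begin{equation}\label{rem}
R(H)=R_1+R_2,\qquad\int|R_1|^{q'}+|R_2|^{\frac{k+1}k}\,dx\lesssim\mathsf x(t).
\end{equation}
The same holds for $R(P_{\le1}H)$.

\begin{lem}\label{lem:energy}
The density $\rho^e$ has velocity $0$, tolerance bounded independently of $\Lambda$, and defect $O(\X')$.
\end{lem}
\begin{proof}
Write $P=P_{\le1}$, $g=bv$ and $\mathcal E=Pf(u)-f(v)$, so that $\partial_tv=J(b^*g+f(v)+\mathcal E)$. Let $\|\varphi\|_\infty\le1$ and $\psi=K*\varphi$. Since $J$ is skew-adjoint,
\begin{equation}\label{localen}
\int\varphi\,\partial_t\rho^e=\tfrac12\jap{g,[\psi,Ja(D)]g}+\jap{g,[\psi,Jb]f(v)}+\tfrac12\jap{f(v),[\psi,J]f(v)}+\jap{\Theta,\mathcal E},
\end{equation}
where $\Theta=J^*(b^*(\psi bv)+\psi f(v))$.

\smallskip\noindent\textit{Step 1. The flux.} Let $w=K*|\varphi'|$. From $\int_{-r}^rK(y+y')\,dy'\lesssim\jap r^{1+\delta}K(y)$, we get
$$|\psi(y)-\psi(y')|\lesssim\jap{y-y'}^{1+\delta}w(y)^{1/2}w(y')^{1/2}.$$
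All functions in the first three terms of \eqref{localen} have bounded spectrum, so we may insert a smooth frequency cutoff. The kernels of $Ja(D)$, $Jb$ and $J$ are then integrable against $\jap x^{1+\delta}$. Indeed, each symbol is a polynomial or is homogeneous of degree larger than $1+\delta$. By Schur's test and $|v|\le1$, these terms are bounded by
$$C\int w(|g|^2+|v|^{2k})\le C'\int|\varphi'|\rho^e.$$

\smallskip\noindent\textit{Step 2. The defect.} We show that $|\jap{\Theta,\mathcal E}|\lesssim\mathsf x(t)$. Since $v=V+PH$ and $Pf(V)=f(V)$,
$$\mathcal E=\mathcal E_1+\mathcal E_2,\qquad\mathcal E_1=[P,f'(V)]H,\qquad\mathcal E_2=PR(H)-R(PH).$$
In $\mathcal E_1$, we may replace $H$ by $u_1$, and the spectrum of $\mathcal E_1$ lies in $\{1/2\le|\xi|\le3\}$. Lemma \ref{lem:point} gives $|\nabla f'(V)|\lesssim\varrho$, so $|\mathcal E_1|\lesssim\varrho\,(\kappa*|H_0|)$.

Split $\Theta=\Theta_0+\Theta_1+\Theta_2$, with
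$$\Theta_0=J^*(b^*(\psi bV)+\psi f(V)),\quad\Theta_1=J^*(b^*(\psi bPH)+\psi f'(V)PH),\quad\Theta_2=J^*(\psi R(PH)).$$
The function $\Theta_0$ has spectrum in $\{|\xi|\le1/32\}$ and satisfies $|\Theta_0|\lesssim\varrho^{1/2}$. In particular, $\jap{\Theta_0,\mathcal E_1}=0$. The part of $\Theta_1$ which pairs with $\mathcal E_1$ is bounded by $\kappa*|H_0|$, so $|\jap{\Theta_1,\mathcal E_1}|\lesssim\mathsf x$.

For $r\in\{q,k+1\}$, the $L^r$ norms of $\mathcal E_1$, $\Theta_1$ and $\Theta_2$ are $O(\|H\|_r)$. Thus \eqref{rem} gives
$$|\jap{\Theta_2,\mathcal E_1}|+|\jap{\Theta_1+\Theta_2,\mathcal E_2}|\lesssim\mathsf x.$$

We are left with $\jap{\Theta_0,\mathcal E_2}=\jap{\Theta_0,R(H)-R(PH)}$. Up to conjugates, each monomial in this difference contains the factor $H-PH=P_{>1}u$ and at least one more factor $H$ or $PH$. If there is exactly one more, it can be restricted to $|\xi|\ge1/2$, since the other factors have very low frequency. Such a term is bounded by $\int\varrho^{1/2}|V|^{k-2}(\kappa*|H_0|)^2\lesssim\mathsf x$.

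With $A=|H|+|PH|$, the remaining integrands are bounded by
$$\varrho^{1/2}|P_{>1}u|\,(|V|^{k-3}A^2+A^{k-1}).$$
Where $A\ge1$, this is $O(A^{k+1})$. Where $A\le1$, it is $O(\varrho|P_{>1}u|^2+|V|^pA^2+A^{k+1})$, since $2k-6\ge p$. The integral is again $O(\mathsf x)$.
\end{proof}

\subsection{The high frequencies}
Fix $\nu$, and write $\chi=\chi_\nu(D)$ and $e=e_\nu$. We have $f'(V)H=UH+\tilde U\bar H$, with $U$ real. In case (K), we take $U=kV^{k-1}$ and $\tilde U=0$. By Lemma \ref{lem:point},
\begin{equation}\label{U}
|U|+|\tilde U|\lesssim\varrho^{1/2},\qquad|\nabla U|+|\nabla\tilde U|\lesssim\varrho.
\end{equation}
We remove the nonresonant term $\tilde U\bar H$ by setting
$$z=\chi u+\tfrac12\chi a(D)^{-1}(\tilde U\bar u_1).$$
Then
\begin{equation}\label{corr}
|z|\lesssim\kappa*|H_0|\lesssim\kappa*|H|,\qquad|z-\chi u|\lesssim\eta\,\kappa*|H|,\qquad\|z-\chi u\|_2^2\lesssim\mathsf x(t).
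\end{equation}

\begin{lem}\label{lem:z}
The function $z$ solves
\begin{equation}\label{zeq}
\partial_tz+iL(D)z=J(Uz)+\varrho^{1/2}F_0+F_1+F_2,\qquad\int|F_0|^2+|F_1|^{q'}+|F_2|^{\frac{k+1}k}\,dx\lesssim\mathsf x(t),
\end{equation}
where $F_1$ and $F_2$ have bounded spectrum. The density $\Po_{1/\theta_0}*\int_{e^\perp}|z|^2$ has velocity $c_\nu$, tolerance $c_0/8$, mass $O(\eta^2)$ and defect $O(\X')$.
\end{lem}
\begin{proof}
Since $\chi f(V)=0$,
$$(\partial_t+iL(D))\chi u=J(U\chi u)+J[\chi,U]u_1+J\chi(\tilde U\bar u_1)+J\chi R(H).$$
The commutator is $O(\varrho\,\kappa*|H_0|)$, and the last term is covered by \eqref{rem}. This proves \eqref{zeq} in case (K).

In case (S), the correction cancels $J\chi(\tilde U\bar u_1)$. It produces the additional terms
$$iU(z-\chi u)+\tfrac12\chi a(D)^{-1}\Big(i[\tilde U,a(D)]\bar u_1+\partial_t\tilde U\,\bar u_1+i\tilde U\,\overline{P_{\le4}P_{>1/8}f(u)}\Big).$$
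The first two are $O(\varrho\,\kappa*|H_0|)$ by \eqref{U}. The equation for $V$ gives $|\partial_tV|\lesssim\varrho^{1/2}+\kappa*|H|^k$, so that
$$|\partial_t\tilde U||u_1|\lesssim\varrho|u_1|+\kappa*|H|^k.$$
In the last term, we may subtract $f(V)$ from $f(u)$. It is then bounded by $\varrho^{1/2}\kappa*(|V|^{k-1}|H|)+\kappa*|R(H)|$. We split each term according to these bounds before applying $\chi a(D)^{-1}$, and \eqref{zeq} follows.

Finally, let $\psi=\Po_{1/\theta_0}*\varphi$. We have
\begin{equation}\label{pot}
2\jap{\psi z,J(Uz)}=0\quad\text{in case (S)},\qquad2\jap{\psi z,J(Uz)}=\int(\psi\,\partial_1U-U\partial_1\psi)|z|^2\quad\text{in case (K)}.
\end{equation}
The term $U\partial_1\psi$ adds $O(\eta)$ to the tolerance in \eqref{flux}. By \eqref{U} and \eqref{corr}, the term $\psi\,\partial_1U$ and the three forcing terms contribute $O(\|\varphi\|_\infty\mathsf x)$.
\end{proof}

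Let $z_M$ be the function obtained by applying this construction to $u^{(M)}$ and scaling back.

\begin{lem}\label{lem:cross}
If $\Lambda$ is large enough, then for all $M\ge\Lambda/32$,
$$\iint\M\rho^e\,\big(|z_M|^2+|\chi_\nu(D/M)u|^2\big)\lesssim\Gamma\eta^2M^{-1}\big(\eta^2+\X_{N/\Lambda}+\X_{NM/\Lambda}\big).$$
\end{lem}
\begin{proof}
By scaling, the density of $z_M$ has velocity $M^{\ell-1}c_\nu$ and tolerance $M^{\ell-1}c_0/8$. Its mass is $O(M^{-2s_c}\eta^2)$ and its defect is $O(M^{-2s_c}\X_{NM/\Lambda})$. The tolerance in Lemma \ref{lem:energy} does not depend on $\Lambda$. We may therefore fix $\Lambda$ so that Lemma \ref{lem:dc} applies to this density and to $\Po_R*\rho^e$, for every $R\ge1$. Note that $\Po_R*\Po_{1/(M\theta_0)}\sim\Po_R$. The bound for $z_M$ now follows from $\ell\ge2$ and
\begin{equation}\label{max}
\M\rho^e\lesssim\frac{\eta^2}{3+T}+\sum_{1\le R\le3+T,\ R\text{ dyadic}}\Po_R*\rho^e.
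\end{equation}
For the difference $z_M-\chi_\nu(D/M)u$, use $\M\rho^e\lesssim\eta^2$ and the last bound in \eqref{corr}, rescaled.
\end{proof}

\subsection{Self-interaction of the high frequencies}\label{sec:self}
\begin{prop}\label{prop:self}
We have $\iint|\chi u|^q+|\chi u|^{k+1}\lesssim\eta\,(\eta^2+\X'+\X'')$.
\end{prop}
\begin{proof}
Since $|\chi u|\lesssim1$ and $q\le k+1$, it suffices to bound the first term.

\medskip\noindent\textbf{Case 1.} $s_c\ge1/2$. Divide $[0,T]$ into $O(1+\eta^{-2}(\X'+\X''))$ intervals $I$ on which $\int_I\mathsf x$ and the defect of $\varrho^e$ are at most $\eta^2$. The density of a free wave $\zeta=\chi e^{-itL(D)}\phi$ has defect zero. Lemmas \ref{lem:dc} and \ref{lem:point}, together with \eqref{max}, give
$$\int_I\!\int|V|^{k-1}|\zeta|^2\lesssim\Gamma\eta^2\|\phi\|_2^2\lesssim\|\phi\|_2^2.$$
We combine the dual of this estimate with \eqref{str} and its dual. The Christ-Kiselev lemma \cite{CK} permits passing to the retarded integral, since the time exponents of the sources are smaller than $k+1$. Duhamel's formula yields
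$$\|\chi u\|_{L^{k+1}(I\times\R^d)}\lesssim\eta+\big\||V|^{\frac{k-1}2}H\big\|_{L^2(I\times\R^d)}+\|R(H)\|_{L^{\frac{k+1}k}(I\times\R^d)}\lesssim\eta.$$
We conclude by summing the $(k+1)$-th powers over the intervals.

\medskip\noindent\textbf{Case 2.} $s_c<1/2$, so that $q=8$. Put
$$Y=\|z\|_{L^8_{t,y}L^2_{e^\perp}}<\infty,\qquad Z=\eta^2+Y^8+\X'+\X''.$$

\smallskip\noindent\textit{Step 1. Decomposition according to velocity.} Take $\beta_0\in C_c^\infty(-1,1)$ with $\sum_j\beta_0(\cdot-j)=1$, and $\tilde\chi\in C_c^\infty(B(\xi_\nu,2\theta_0))$ equal to $1$ on $B(\xi_\nu,\theta_0)$. For $\theta\ll\theta_0$, let $\Pi_j$ have symbol $\beta_0(\partial_eL(\xi)/\theta-j)\tilde\chi(\xi)$. The family $(\Pi_j)_j$ has an $\ell^2$-valued symbol in $S_\theta$. Define
$$z_j=\Pi_jz,\qquad\sigma_j^\theta=\Po_{1/\theta}*\int_{e^\perp}|z_j|^2.$$
We claim that $\sigma_j^\theta$ has velocity $j\theta$, tolerance $O(\theta)$ and defect $\Delta_j$, where
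\begin{equation}\label{defects}
\sum_j\Delta_j\lesssim\theta^{-1}Z.
\end{equation}

Let $\|\varphi_j\|_\infty\le1$ and $\psi_j=\Po_{1/\theta}*\varphi_j$. We differentiate $\int\psi_j|z_j|^2$ using \eqref{zeq}. By \eqref{sector}, on each line parallel to $e$ which meets the spectrum of $z_j$, the function $L-j\theta\,\xi\cdot e$ has a nondegenerate critical point within $O(\theta)$ of that spectrum. Taking $L_\perp$ to be the critical value, we see that \eqref{flux} applies with $c=j\theta$. This gives the velocity and a tolerance $O(\theta)$.

For the other terms, let $W=\Po_{1/\theta}*\varrho^e$. Then $\theta\varrho^e\lesssim W\lesssim\M\varrho^e$. Lemma \ref{lem:cross}, used at frequency $N/\Lambda$ with $M=\Lambda$, gives $\iint W|z|^2\lesssim Z$.

The function $U$ satisfies \eqref{lip} with $w=W$. To see this, choose $y_0$ within $1/\theta$ of $x\cdot e$ such that $\varrho^e(y_0)\lesssim W(x\cdot e)$. Join $x$ to $x'$ by moving along $e$ to the hyperplane $y=y_0$, then inside this hyperplane, and then along $e$ again. Integrating $|\nabla U|\lesssim\varrho^e$ on this path gives \eqref{lip}. By Lemma \ref{lem:comm},
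$$\sum_j\big|\jap{\psi_jz_j,[\Pi_jJ,U]z}\big|\lesssim\theta^{-1}\|z\|_{L^2(W)}^2.$$
The remaining potential term $2\jap{\psi_jz_j,UJz_j}$ vanishes in case (S). In case (K), it equals $-\int\partial_1(\psi_jU)|z_j|^2$. Since $|U|\lesssim\theta+\theta^{-1}\varrho^e$ and $|\psi_j'|\lesssim\theta$,
$$|\partial_1(\psi_jU)|\lesssim\theta\,\Po_{1/\theta}*|\varphi_j'|+\theta^{-1}W.$$
The first summand is part of the tolerance. The second contributes $O(\theta^{-1}\|z\|_{L^2(W)}^2)$ after summation in $j$.

Lemma \ref{lem:comm} also gives
$$\sum_j\int|z_j|\,|\Pi_j(\varrho^{1/2}F_0)|\lesssim\theta^{-1/2}\|z\|_{L^2(W)}\|F_0\|_2.$$
If $F$ has bounded spectrum and $r\ge2$, the same lemma on slabs of width $1/\theta$, with H\"older's and Bernstein's inequalities, gives
$$\sum_j\int|z_j|\,|\Pi_jF|\lesssim\theta^{-1/2}\|z\|_{L^r_yL^2_{e^\perp}}\|F\|_{r'}.$$
We apply this to $F_1$ with $r=8$ and to $F_2$ with $r=k+1$, recalling that $\|z\|_{L^\infty_yL^2_{e^\perp}}\lesssim1$. Integration in time proves \eqref{defects}.

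\smallskip\noindent\textit{Step 2. A bilinear estimate.} The masses of the densities $\sigma_j^\theta$ satisfy $m_j\lesssim\eta^2$. Testing with $\varphi=1$ shows that $\sum_jm_j\lesssim\eta^2+\sum_j\Delta_j$. Let $Q$ be a large constant multiple of $\Gamma$. Write $j\approx j'$ if $C_1<|j-j'|\le3Q$, where $C_1$ is a constant large enough for Lemma \ref{lem:dc} to apply. Then
$$\sum_{j\approx j'}\iint\sigma_j^\theta\sigma_{j'}^\theta\lesssim Q\,\theta^{-2}\eta^2Z.$$
Since $\sigma_j^\theta\lesssim\theta\eta^2$ pointwise, the function $B_\theta=\max_{j\approx j'}(\sigma_j^\theta\sigma_{j'}^\theta)^{1/4}$ satisfies
\begin{equation}\label{broad}
\|B_\theta\|_{L^8_{t,y}}^8\lesssim Q\eta^6Z,\qquad\text{uniformly in }\theta.
\end{equation}

\smallskip\noindent\textit{Step 3. Summation over scales.} Let $\theta_i=\theta_0Q^{-i}$ and $A_i=\max_j(\sigma_j^{\theta_i})^{1/2}$. On each line parallel to $e$, the spectrum of $z_j$ has diameter $O(\theta)$. Hence $\int_{e^\perp}|z_j|^2\lesssim\sigma_j^\theta$. In particular, $\|z(t,y)\|_{L^2_{e^\perp}}\lesssim QA_1$.

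Decompose a piece at scale $\theta_i$ into pieces at scale $\theta_{i+1}$. Lemma \ref{lem:comm} and the bound $\Po_{1/\theta_i}*\Po_{1/\theta_{i+1}}\lesssim\Po_{1/\theta_{i+1}}$ give
$$(\sigma_j^{\theta_i})^{1/2}\le C\sum_{j'}(\sigma_{j'}^{\theta_{i+1}})^{1/2},$$
with at most $3Q$ consecutive indices $j'$ and with $C$ independent of $Q$. Separating the indices within $C_1$ of the largest term from the others, we obtain
$$A_i\le C'A_{i+1}+C'QB_{\theta_{i+1}}.$$
We iterate until $i=\lceil\log\Gamma\rceil$. At that point $\theta_i\le1/(3+T)$, and so $\|A_i\|_8^8\lesssim(\theta_i\eta^2)^3\eta^2T\lesssim\eta^8$. With \eqref{broad}, this gives
$$Y^8\lesssim\Gamma^C\eta^6Z\le\eta^5Z.$$
We absorb $Y^8$ into the left-hand side. Bernstein's inequality and \eqref{corr} finish the proof.
\end{proof}

\subsection{Induction on frequency}
\begin{proof}[Proof of Theorem \ref{thm:ac}]
We claim that there is $c>0$ such that, for $N\ge\Lambda^3\epsilon^{1/(2h)}$,
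\begin{equation}\label{rec}
\X_N\lesssim\epsilon_N^3+\epsilon_N\sum_{M\ge\Lambda^{-3}}M^{-c}\X_{NM}.
\end{equation}
We check this after replacing $u$ by $u^{(N)}$. For $r\in\{q,k+1\}$,
$$\|\chi_\nu(D/M)u\|_{L^r_{t,x}}=M^{\frac{2h}{k-1}-\frac{d+\ell}r}\|\chi_\nu(D)u^{(M)}\|_{L^r_{t,x}},$$
and the exponent is at most $-2s_c/(k+1)<0$. Thus Proposition \ref{prop:self} bounds the last two terms of $\X$ by the right-hand side of \eqref{rec}. It bounds $\iint|v-V|^{k+1}$ in the same way.

For the first term of $\X$, decompose $P_{>\Lambda/64}u$ into the pieces $\chi_\nu(D/M)u$. On each piece, use $\rho\lesssim\M\rho^{e_\nu}$ and Lemma \ref{lem:cross}.

For the second term, Lemma \ref{lem:point} and Young's inequality give
$$v_*^p|P_{>1}u|^2\lesssim\big(\min_\nu\M\varrho^{e_\nu}\big)|P_{>1}u|^2+(v-V)_*^{k+1}+|P_{>1}u|^{k+1}.$$
The first summand is handled by Lemma \ref{lem:cross} at frequency $N/\Lambda$. The other two have already been estimated, since $\|(v-V)_*\|_{k+1}\lesssim\|v-V\|_{k+1}$ for functions of bounded spectrum. This proves \eqref{rec}.

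Now return to the original solution, and let $\mathcal Y(\lambda)=\sup_{N\ge\lambda}\epsilon_N^{-3}\X_N$. This is finite because $u$ is smooth. By \eqref{rec}, \eqref{small} and the slow variation of $\epsilon_N$,
$$\mathcal Y(\lambda)\le C+\epsilon^{1/3}\mathcal Y(\lambda/\Lambda^3),\qquad\lambda\ge\Lambda^3\epsilon^{1/(2h)}.$$
For $\epsilon^{1/(2h)}\le N\le1$, we also have the trivial bound $\X_N\lesssim N^{-C}(T+\X_1)$. Indeed, the weighted terms and the frequencies between $N$ and $1$ are bounded at each time, while the $L^q$ and $L^{k+1}$ integrals of $P_{>1}u$ are part of $\X_1$.

Starting from $\lambda=1/\Lambda$, we can iterate at least $c\log(1/\epsilon)$ times. Therefore
$$\mathcal Y(1/\Lambda)\le2C+\epsilon^{-C'}\exp\big(-c'\log^2(1/\epsilon)\big)\big(T+\mathcal Y(1/\Lambda)\big).$$
By assumption, $\log(3+T)\le C_0^{-2}\log^2(1/\epsilon)$. For $C_0$ large, we conclude that $\mathcal Y(1/\Lambda)\lesssim1$. Lemma \ref{lem:energy} with $\varphi=1$ now gives $|\En_N(t)-\En_N(0)|\lesssim\X_{N/\Lambda}\lesssim\epsilon_N^3$ for all $N\ge1$.
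\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:lwp} and approximation, it suffices to prove a priori bounds for $H^\infty$ solutions, in $\mathcal H$ and in $H^s$ with $s_c<s<h$. The symmetries $u\mapsto u(-t,-x)$ in case (K) and $u\mapsto\bar u(-t,x)$ in case (S) reduce us to an interval $[0,T]$.

Let $\varpi(N)=\omega(N)$ or $\varpi(N)=N^{s-s_c}$, according to the space. By the Gagliardo-Nirenberg inequality, $\|g\|_{k+1}^{k+1}\lesssim\|g\|_{\dot H^h}^2\|g\|_{\dot H^{s_c}}^{k-1}$. Since $N^{h-s_c}/\varpi(N)$ grows geometrically,
$$\sum_{N\ge1}\varpi(N)^2\En_N(0)\le R^2/4,$$
where $R$ depends only on the norm of $u_0$.

Put $\epsilon_N=R/\varpi(N)$ and take $C_*>C_0\sqrt\ell$. The conditions on $\epsilon_N$ in Theorem \ref{thm:ac} hold for $N\ge N_0(R,T)$. The function $\sup_{N\ge N_0}\epsilon_N^{-2}\En_N(t)$ is continuous and is initially at most $1/4$. As long as it stays below $1$, Theorem \ref{thm:ac} bounds it by $1/4+C\epsilon_{N_0}\le1/2$. It therefore stays below $1/2$ on $[0,T]$.

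Using the conservation of mass for the frequencies below $N_0$, the square of the norm of $u(t)$ is bounded by a constant multiple of
$$N_0^{2s_c}\varpi(N_0)^2\|u_0\|_2^2+\sum_{N\ge N_0}\varpi(N)^2\big(\En_N(0)+C\epsilon_N^3\big).$$
The sum is $O(R^2+R^3)$, since $\sum_N\varpi(N)^{-1}<\infty$. This is the required bound. In $H^s$, we may choose $N_0\le C(R)\exp(C_s\sqrt{\log(3+T)})$, which gives the growth estimate. The case $s\ge h$ follows from persistence of regularity.
\end{proof}

\section{Application I: equations of Korteweg-de Vries type}\label{sec:kdv}
\begin{proof}[Proof of Theorem \ref{thm:kdv}]
This is case (K) with $d=1$, $a(\xi)=|\xi|^\alpha$ and $h=\alpha/2$. The condition $k>2\alpha+1$ means that $s_c>0$, and $s_c<1/2<h$. As $k\ge17$, Theorem \ref{thm:main} applies.
\end{proof}
The values $1<\alpha<2$ give dispersion-generalized Benjamin-Ono equations, $\alpha=2$ gives the generalized Korteweg-de Vries equation, and $\alpha=4,6,\dots$ give its higher-order versions.

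\section{Application II: equations of Zakharov-Kuznetsov type}\label{sec:zk}
\begin{proof}[Proof of Theorem \ref{thm:zk}]
This is case (K) with $a(\xi)=|\xi|^{2h}$, under the first alternative in \eqref{hyp}.
\end{proof}
If $2h\ge d\ge2$, the theorem covers every odd $k\ge\max\{5,1+4h/(d-1)\}$. In particular, for $d=2$, $h=1$ and odd $k\ge5$, the local solutions considered in \cite{CL} are all global.

\section{Application III: equations of Schr\"odinger type}\label{sec:nls}
\begin{proof}[Proof of Theorem \ref{thm:nls}]
A positive homogeneous polynomial is even, and it is either a quadratic form or has $h\ge2$. We are thus in case (S). The assumptions give $0<s_c<d/2\le h$, and $(d-1)(k-1)\ge4h$ is equivalent to $s_c\ge1/2$. Theorem \ref{thm:main} applies.
\end{proof}
For the Laplacian in $\R^2$, the $H^s$ statement is known \cite{planar}. The theorem also applies to $\xi_1^4+\xi_2^4$, whose Hessian degenerates, and to the nonconvex symbol $\xi_1^4-\xi_1^2\xi_2^2+\xi_2^4$, in both cases for every odd $k\ge9$.

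\end{document}
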